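\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gK}{\mathfrak K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\pscal}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{\bf Convexity of the Ground State Energy and Phase Separation in the Attractive Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The attractive Hubbard model is the simplest lattice description of fermions that bind into pairs. We prove that its ground state energy is a convex function of the number of pairs. This holds on every finite graph, at every coupling and filling, and for every time-reversal invariant one-body Hamiltonian. In particular, pairs never bind to each other. For the half-filled repulsive model on a bipartite graph, it follows that no value of the magnetization is skipped and that the saturation field is the one-magnon field.

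We also show that the response of the density is dominated by the response to a pairing field, at any temperature. Hence, in dimensions one and two, there is neither phase separation nor a spontaneous periodic charge density wave at positive temperature. In all other cases, either phenomenon forces superconducting order.
\end{abstract}

\section{Introduction}

Spin-$1/2$ fermions with a local attraction on a finite set of sites $\Lambda$ are described by the Hubbard Hamiltonian
\begin{equation}\label{Hubbard}
H=\sum_{x,y\in\Lambda}\ \sum_{\sigma=\up,\dn}t_{xy}\,a^*_{x\sigma}a_{y\sigma}-\sum_{x\in\Lambda}U_x\,n_{x\up}n_{x\dn},\qquad U_x\geq0.
\end{equation}
Here $t$ is a real symmetric matrix, whose diagonal contains the external potential, and $n_{x\sigma}=a^*_{x\sigma}a_{x\sigma}$. We denote by $E(N)$ the lowest eigenvalue of $H$ with $N$ particles.

This is the standard model for the crossover between weakly bound Cooper pairs and tightly bound bosonic molecules \cite{MRR}. In both regimes it is usually taken for granted that the attraction is used up once the pairs have formed, so that the pairs repel each other. The alternative is that they gather into larger clusters, or into a dense droplet surrounded by a dilute phase. For a finite system, the absence of such behavior is expressed by the inequality
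\begin{equation}\label{convex_intro}
E(2k+2)-E(2k)\geq E(2k)-E(2k-2).
\end{equation}
When \eqref{convex_intro} fails, the particle number $2k$ is skipped as the chemical potential increases.

The analogous question for electrons in a Coulomb field was raised in \cite{PPLB,Lieb83}, and Di Marino, Lewin and Nenna \cite{DLN} answered it negatively for nuclei of fractional charge. For \eqref{Hubbard}, the homogeneous chain can be treated by the Bethe ansatz \cite{LW,Takahashi}, and numerical work on the square lattice has found no phase separation \cite{MSD}. The rigorous results on general graphs mostly rest on Lieb's reflection positivity in spin space \cite{Lieb89}. This method compares an odd particle number with its two even neighbors (see Tian \cite{Tian}) and bounds the spin susceptibility \cite{KK}, but it does not compare three even sectors. In two dimensions and at positive temperature, Koma and Tasaki \cite{KT} proved that the pair correlations decay. Their argument relies on a continuous symmetry, so it says nothing about a jump of the density or about a charge density wave. An argument against phase separation on the square lattice, based on the $\eta$-pairing symmetry, was proposed by Su \cite{Su}; we do not use it. For recent work on the orders of the half-filled model, see \cite{Neel,NoSC}. We know of no proof of \eqref{convex_intro} for general graphs, nor for $\Z^d$ with $d\geq2$ at arbitrary filling and coupling.

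\medskip

In this paper we prove \eqref{convex_intro} without any assumption on the geometry, the potential or the strength of the attraction (Theorem \ref{thm_convex}). Spin-orbit coupling and pair hopping are allowed. Our second result (Theorem \ref{thm_dom}) compares the density with the pair field $b_x=a_{x\dn}a_{x\up}$. It contains the bound
\begin{equation}\label{corr_intro}
\big|\pscal{n_xn_y}-\pscal{n_x}\pscal{n_y}\big|\leq 2\pscal{b_x^*b_y},\qquad n_x=n_{x\up}+n_{x\dn},\quad x\neq y,
\end{equation}
valid in every grand-canonical Gibbs state. We deduce in Theorem \ref{thm_thermo} that, for $d\leq2$ and at positive temperature, the density of the infinite system depends continuously on the chemical potential and on any periodic potential.

The difficulty is the following. The operator $e^{-\beta H}$ is an average of evolutions of free fermions in a random potential, and \eqref{convex_intro} and \eqref{corr_intro} are elementary for free fermions. But neither log-concavity nor a bound on a truncated correlation is preserved by averaging in general. What is preserved here is a stronger property, namely the absence of zeros of certain traces when pair sources are put in the upper half-plane. Time reversal makes the free traces into Pfaffians of Hermitian matrices. Each interaction term then acts on them as $1-G\,\partial_u\partial_v$ with $G\geq0$, and this operator creates no zeros.

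The tools have a long history. The last fact is due to Lieb and Sokal \cite{LS}. It generalizes the mechanism behind the Heilmann--Lieb theorem \cite{HL}; see \cite{BB} for the general theory. Applying such operators to a determinant is the device of Marcus, Spielman and Srivastava \cite{MSS}. Lee--Yang theorems for quantum spins go back to Asano \cite{Asano} and Suzuki and Fisher \cite{SF}, and correlation inequalities were derived from the location of zeros by Dunlop \cite{Dunlop}. The decoupling by random signs is a variant of Hirsch's \cite{Hirsch}, and the role of Kramers degeneracy is familiar from the sign problem \cite{WZ}.

\medskip

Section \ref{sec_model} introduces the class of Hamiltonians and states the results. The property of the zeros is established in Section \ref{sec_prelim}. The three theorems are proved in Sections \ref{sec_convex}, \ref{sec_dom} and \ref{sec_thermo}.

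\section{Model and main results}\label{sec_model}

\subsection{Time-reversal invariant pairing Hamiltonians}

Let $n=|\Lambda|$ and $\gH=\ell^2(\Lambda,\C^2)$. Time reversal is the anti-unitary map $T$ defined by $T\delta_{x\up}=\delta_{x\dn}$ and $T\delta_{x\dn}=-\delta_{x\up}$. We have $T^2=-1$ and $Tf\perp f$. Every $T$-invariant subspace therefore has an orthonormal basis of the form $(u_j,Tu_j)_j$, which we call a \emph{Kramers basis}.

We work in the fermionic Fock space over $\gH$, with vacuum $\Omega$ and number operator $\cN$. For an operator $A$ on $\gH$, we write $\Gamma(A)=\bigoplus_N\wedge^NA$, and $d\Gamma(A)$ for the corresponding one-body operator. The creation operator $a^*(f)$ is linear in $f$. A pair of time-reversed particles is created by
$$b(f)^*=a^*(f)\,a^*(Tf),$$
and we put $b_x=b(\delta_{x\up})$, so that $b_x^*b_x=n_{x\up}n_{x\dn}$.

We say that a Hamiltonian is \emph{admissible} when
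\begin{equation}\label{admissible}
H=d\Gamma(h)-\sum_{i,j=1}^JG_{ij}\,b(f_i)^*b(f_j),\qquad h=h^*,\quad hT=Th,\quad G_{ij}=G_{ji}\geq0,
\end{equation}
where $f_1,\dots,f_J$ are arbitrary vectors of $\gH$. The Hubbard model \eqref{Hubbard} corresponds to $f_x=\delta_{x\up}$ and $G_{xy}=U_x\delta_{xy}$. Off-diagonal entries of $G$ describe pair hopping, as in the reduced BCS Hamiltonian. Non-orthogonal $f_j$ arise when \eqref{Hubbard} is projected onto a set of bands. Adding a chemical potential, or any $\sum_xv_xn_x$ with $v$ real, preserves admissibility.

\subsection{Convexity in the number of pairs}

Let $E(N)$, $0\leq N\leq2n$, be the lowest eigenvalue of $H$ on $\wedge^N\gH$.

\begin{theorem}[Convexity of the ground state energy]\label{thm_convex}
Let $H$ be admissible. Then
\begin{align}
E(2k-2)+E(2k+2)&\geq 2E(2k),&&1\leq k\leq n-1,\label{even}\\
E(2k)+E(2k+2)&\leq 2E(2k+1),&&0\leq k\leq n-1.\label{odd}
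\end{align}
In particular, for every even $N$ there is a $\mu\in\R$ such that $H-\mu\cN$ has a ground state with $N$ particles.
\end{theorem}

\begin{remark}
The main statement is \eqref{even}. For the model \eqref{Hubbard}, inequality \eqref{odd} is a known consequence of spin reflection positivity \cite{Lieb89,Tian}.
\end{remark}

\begin{remark}
Equality in \eqref{even} can hold for all $k$, for instance when $t=0$ and $U_x$ is constant. The form of the attraction matters. For the time-reversal invariant operator $-n_xn_y$ on two sites, one finds $E(0)=0$, $E(2)=-1$ and $E(4)=-4$, which violates \eqref{even}.
\end{remark}

By a \emph{periodic attractive Hubbard model} on $\Z^d$ we mean the operator $d\Gamma(h)-\sum_xU_xn_{x\up}n_{x\dn}$, where $h=h^*$ has finite range and commutes with $T$, where $U_x\geq0$, and where $h$ and $U$ are invariant under a subgroup of finite index of $\Z^d$. Its restriction $H_\Lambda$ to a finite set is admissible.

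\begin{corollary}[Pairs do not bind]\label{cor_bind}
Consider a periodic attractive Hubbard model on $\Z^d$, and let $E_\infty(N)$ be the bottom of its $N$-particle spectrum. Then $E_\infty(2k)=kE_\infty(2)$ for all $k\geq1$.
\end{corollary}

\begin{proof}
Since $E(0)=0$, inequality \eqref{even} gives $E(2k)\geq kE(2)$ for each $H_\Lambda$. Finitely supported functions are dense, so these energies converge to $E_\infty(2k)$ and $E_\infty(2)$ as $\Lambda$ increases to $\Z^d$. For the opposite inequality, take the wedge product of $k$ distant translates of a finitely supported approximate two-particle minimizer.
\end{proof}

Theorem \ref{thm_convex} also applies to the repulsive model at half filling,
\begin{equation}\label{repulsive}
H_{\rm rep}=\sum_{x,y,\sigma}t_{xy}\,a^*_{x\sigma}a_{y\sigma}+\sum_xU_x\Big(n_{x\up}-\frac12\Big)\Big(n_{x\dn}-\frac12\Big),\qquad U_x\geq0.
\end{equation}
We assume that $t$ is real, symmetric and bipartite: there are signs $\epsilon_x$ such that $t_{xy}=0$ whenever $\epsilon_x=\epsilon_y$. Let $\mathcal E(M)$ be the lowest energy with $n$ particles and $S^z=M$.

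\begin{corollary}[No magnetization step is skipped]\label{cor_mag}
The function $\mathcal E$ is convex on $\{-n/2,-n/2+1,\dots,n/2\}$. Hence each $M$ minimizes $\mathcal E(M)-BM$ for some field $B$, and $M=n/2$ does so if and only if $B\geq\mathcal E(n/2)-\mathcal E(n/2-1)$.
\end{corollary}

\begin{proof}
The particle-hole transformation $a_{x\dn}\mapsto\epsilon_xa^*_{x\dn}$ \cite{Shiba} reverses the sign of the interaction in \eqref{repulsive}. Up to a constant, the result is of the form \eqref{Hubbard}. The sector with $n$ particles and $S^z=M$ is sent to the sector with $k=M+n/2$ particles of each spin. By $SU(2)$ invariance, the lowest energy in the latter is $E(2k)$.
\end{proof}

In frustrated magnets, by contrast, multi-magnon bound states can determine the saturation field; see, e.g., \cite{RP}.

\subsection{Density response and pairing response}

For $0<\beta<\infty$, we denote by $\pscal{\cdot}$ the Gibbs state of $H$ on the whole Fock space. The chemical potential is included in $h$.

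\begin{theorem}[Pairing dominates the density]\label{thm_dom}
Let $H$ be admissible and $0<\beta<\infty$. For $\lambda:\Lambda\to\R$, put
$$V=\sum_x\lambda_xn_x,\qquad \Delta=\sum_x|\lambda_x|\,(b_x+b_x^*).$$
Then
\begin{equation}\label{dom}
\tr e^{-\beta(H-V)}\ \tr e^{-\beta(H+V)}\leq\Big(\tr e^{-\beta(H-\Delta)}\Big)^2.
\end{equation}
Moreover, for all $x\neq y$,
\begin{equation}\label{corr}
\big|\pscal{n_xn_y}-\pscal{n_x}\pscal{n_y}\big|\leq 2\pscal{b_x^*b_y}.
\end{equation}
\end{theorem}

The right side of \eqref{corr} is real by time-reversal invariance. The constant $2$ is optimal, since Wick's theorem gives equality for \eqref{Hubbard} when $U=0$.

\subsection{Phase separation in the thermodynamic limit}

Consider a periodic attractive Hubbard model on $\Z^d$ and a periodic function $w:\Z^d\to[-1,1]$, whose period may be larger than that of the model. We define the two pressures
\begin{align*}
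p(s)&=\lim_\Lambda\frac1{\beta|\Lambda|}\log\tr\exp\Big(-\beta H_\Lambda+\beta s\sum_{x\in\Lambda}w_xn_x\Big),\\
q(s)&=\lim_\Lambda\frac1{\beta|\Lambda|}\log\tr\exp\Big(-\beta H_\Lambda+\beta s\sum_{x\in\Lambda}|w_x|(b_x+b^*_x)\Big),
\end{align*}
along a sequence of growing cubes. For $\beta=\infty$ they are replaced by minus the ground state energies per site. As for any periodic finite-range interaction, the limits exist and are convex in $s$.

When $w\equiv1$, the derivative $p'$ is the density, and a jump of $p'$ is what is meant by phase separation. When $w$ has zero mean over each class of sites equivalent under the periods of the model, a jump of $p'$ at $0$ signals a spontaneous charge density wave. The number $q'(0^+)$ is the spontaneous pairing amplitude.

\begin{theorem}[Absence of phase separation]\label{thm_thermo}
For every $d\geq1$ and $0<\beta\leq\infty$, we have
\begin{equation}\label{jump}
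p'(0^+)-p'(0^-)\leq 2\,q'(0^+).
\end{equation}
If $d\leq2$ and $\beta<\infty$, then $p$ is continuously differentiable on $\R$, and
\begin{equation}\label{modulus}
|p'(s)-p'(s')|\leq C\left(\frac{\beta}{\big|\log|s-s'|\big|}\right)^{1/2}\qquad\text{for }0<|s-s'|\leq\frac12 .
\end{equation}
The constant $C$ depends only on the off-site part of $h$.
\end{theorem}

By the transformation used for Corollary \ref{cor_mag}, the magnetization of a periodic half-filled model \eqref{repulsive} is then a continuous function of the field, for $d\leq2$ and $\beta<\infty$.

\begin{remark}
For $\beta=\infty$ or $d\geq3$, we do not exclude a jump of the density. We only prove that it cannot occur without superconducting order. No more can be said in this generality. Indeed, take $h=U/2$ with $U>0$ constant, $w\equiv1$ and $\beta=\infty$. Then $p(s)=\max(0,2s)$ and $q(s)=|s|$, so \eqref{jump} is an equality.
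\end{remark}

\section{Preliminaries}\label{sec_prelim}

\subsection{Stable polynomials}

We call a polynomial in several complex variables \emph{stable} if it is identically zero, or if it does not vanish when all its variables have positive imaginary part. By Hurwitz's theorem, a locally uniform limit of stable polynomials of bounded degree is stable. In particular, stability is preserved when a variable is given a real value. It is also preserved when two variables are identified, or when a variable is multiplied by a non-negative number. A non-zero stable polynomial in one variable with real coefficients has only real roots.

We need the following special case of a result of \cite{LS}. Its short proof is given in Appendix \ref{app}.

\begin{lemma}[Lieb--Sokal]\label{lem_LS}
Let $P$ be a stable polynomial of degree at most one in each of two of its variables $u$ and $v$. Then $(1-G\,\partial_u\partial_v)P$ is stable for every $G\geq0$.
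\end{lemma}

\subsection{Pfaffians with a time-reversal symmetry}

Let $\gK$ be a finite-dimensional Hilbert space with an anti-unitary map $\cT$ such that $\cT^2=-1$. In the exterior algebra of $\gK$ we write
$$[u]=u\wedge\cT u,\qquad u\in\gK.$$
These elements commute with each other and satisfy $[u]^2=0$. An element of $\wedge^2\gK$ is called \emph{real} if it is a linear combination of the $[u]$ with real coefficients. For instance,
\begin{equation}\label{polar}
u\wedge\cT v+v\wedge\cT u=[u+v]-[u]-[v]
\end{equation}
is real. We denote by $\int$ a Berezin integral, that is, a fixed non-zero multiple of the coefficient of top degree.

\begin{lemma}[Stability of the Pfaffian]\label{lem_Pf}
Let $\omega\in\wedge^2\gK$ be real and let $u_1,\dots,u_r\in\gK$. Then
$$P(z_1,\dots,z_r)=\int\exp\Big(\omega+\sum_{j=1}^rz_j[u_j]\Big)$$
is stable, and has degree at most one in each variable.
\end{lemma}

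\begin{proof}
The bound on the degree follows from $[u_j]^2=0$. In a Kramers basis we have $\cT u=\mathsf J\bar u$, where $\mathsf J$ is real, orthogonal and antisymmetric. Identify $u\wedge v$ with the antisymmetric matrix $uv^t-vu^t$. To an element of $\wedge^2\gK$ with matrix $Q$, associate the matrix $Q\mathsf J$. Since $(\cT u)^*=-u^t\mathsf J$, the matrix associated with $[u]$ is
$$uu^*+(\cT u)(\cT u)^*\geq0.$$
Thus $\omega$ corresponds to a Hermitian matrix $X$, and each $[u_j]$ to a matrix $X_j\geq0$.

The integral of the exponential is a multiple of the Pfaffian. Hence $P(z)^2=c\det(X+\sum_jz_jX_j)$ with $c\neq0$. Suppose that $P(z)=0$ with all $\Im z_j>0$, and let $v\neq0$ be in the kernel of $X+\sum_jz_jX_j$. Taking the imaginary part of the quadratic form gives $X_jv=0$ for all $j$, and then $Xv=0$. In this case $P$ vanishes identically.
\end{proof}

\subsection{A Lee--Yang property for traces in Fock space}

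For $f,g\in\gH$, we introduce the source
\begin{equation}\label{defK}
K(f,g)=b(f)^*-b(g)+a^*(f)a(Tg)-a^*(Tf)a(g).
\end{equation}
Four special cases will be used:
\begin{equation}\label{special}
K(\delta_{x\up},0)=b_x^*,\qquad K(0,\delta_{x\up})=-b_x,\qquad K_x^\pm:=K(\delta_{x\up},\mp\delta_{x\dn})=b_x^*-b_x\pm n_x.
\end{equation}

\begin{proposition}[Stability of traces]\label{prop_LY}
Let $W_1,\dots,W_L$ be operators on Fock space, each of one of the following types:
\begin{enumerate}
\item $\Gamma(A)$, where $AT=TA$;
\item $1+G\,b(f)^*b(g)$, where $G\geq0$ and $f,g\in\gH$;
\item $1+zK(f,g)$, where $f,g\in\gH$ and $z$ is a complex variable, a different one for each such factor.
\end{enumerate}
Then $\tr(W_1\cdots W_L)$ is a stable polynomial in the variables $z$, with real coefficients.
\end{proposition}

\begin{proof}
When the variables are real, every factor commutes with the anti-unitary second quantization of $T$, which sends $a^*(f)$ to $a^*(Tf)$. The trace is then real, and so are its coefficients.

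For $1\leq\ell\leq L$, introduce Grassmann variables $\bar\psi_\ell(f)$ and $\psi_\ell(f)$, respectively linear and anti-linear in $f\in\gH$. Put $\psi_{L+1}=-\psi_1$. For an operator $A$ on $\gH$, write $\bar\psi A\psi=\sum_e\bar\psi(Ae)\psi(e)$, where $e$ runs over an orthonormal basis. The normal symbol of an operator is obtained by writing it in normal order and replacing $a^*,a$ by $\bar\psi,\psi$. If $w_\ell$ is the normal symbol of $W_\ell$, the coherent state formula for the trace \cite[Ch.~1--2]{NO} reads
\begin{equation}\label{trace_formula}
\tr(W_1\cdots W_L)=\int\ \prod_{\ell=1}^Le^{-\bar\psi_\ell\psi_\ell+\bar\psi_\ell\psi_{\ell+1}}\,w_\ell(\bar\psi_\ell,\psi_{\ell+1}).
\end{equation}
All the factors in the integrand are even, so their order is irrelevant.

Let $\gK$ be the linear span of the Grassmann variables. Define $\cT\bar\psi_\ell(f)=\bar\psi_\ell(Tf)$ and $\cT\psi_\ell(f)=\psi_\ell(Tf)$. This map is anti-unitary for the natural scalar product, and $\cT^2=-1$.

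If $AT=TA$, then $\bar\psi_\ell A\psi_{\ell'}$ is real. Indeed, in a Kramers basis it is a sum of terms
$$\bar\psi_\ell(Ae)\,\psi_{\ell'}(e)+\bar\psi_\ell(TAe)\,\psi_{\ell'}(Te),$$
each of which has the form \eqref{polar} with $u=\bar\psi_\ell(Ae)$ and $v=-\psi_{\ell'}(Te)$.

We now compute the symbols of the three types of factors. The symbol of $\Gamma(A)$ is $\exp(\bar\psi(A-1)\psi)$, the exponential of a real element. The symbol of $b(f)^*$ is $[\bar\psi(f)]$, and that of $b(g)=a(Tg)a(g)$ is $-[\psi(g)]$. A factor of the second type therefore has the symbol
$$1-G\,[\bar\psi(f)]\,[\psi(g)]=(1-G\,\partial_u\partial_v)\,e^{u[\bar\psi(f)]+v[\psi(g)]}\Big|_{u=v=0}.$$
Finally, by \eqref{defK}, the symbol of $K(f,g)$ is
$$\big(\bar\psi(f)+\psi(g)\big)\big(\bar\psi(Tf)+\psi(Tg)\big)=[\bar\psi(f)+\psi(g)].$$
A factor of the third type thus has the symbol $\exp\big(z[\bar\psi(f)+\psi(g)]\big)$.

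Introduce two new variables $u_\ell,v_\ell$ for each factor of the second type, and let $G_\ell$ be its coupling. Formula \eqref{trace_formula} becomes
$$\tr(W_1\cdots W_L)=\prod_\ell\big(1-G_\ell\,\partial_{u_\ell}\partial_{v_\ell}\big)P(z,u,v)\Big|_{u=v=0},$$
where $P$ is a polynomial of the form treated in Lemma \ref{lem_Pf}. Each differential operator preserves stability by Lemma \ref{lem_LS}, and does not increase the degrees. Setting $u=v=0$ preserves stability as well.
\end{proof}

Let $H$ be as in \eqref{admissible}. For $m\geq1$ and $\tau=\beta/m$, we put
\begin{equation}\label{Trotter}
S_m=\Gamma(e^{-\tau h})\prod_{i,j=1}^J\big(1+\tau G_{ij}\,b(f_i)^*b(f_j)\big),
\end{equation}
with any fixed order of the factors. We have $S_m=1-\tau H+O(\tau^2)$, hence $S_m^m\to e^{-\beta H}$ as $m\to\infty$. Passing to the limit in Proposition \ref{prop_LY}, we see that its conclusion still holds when one of the factors is $e^{-\beta H}$.

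\section{Proof of Theorem \ref{thm_convex}}\label{sec_convex}

Define the paired states and their amplitudes
$$\Omega_k=\sum_{\substack{X\subset\Lambda\\|X|=k}}\ \prod_{x\in X}b_x^*\,\Omega=\frac1{k!}\Big(\sum_xb_x^*\Big)^k\Omega,\qquad Z_k(\beta)=\pscal{\Omega_k,e^{-\beta H}\Omega_k}.$$
Note that $\|\Omega_k\|^2=\binom nk$ and $Z_0=1$.

\medskip

\noindent{\bf Step 1:} {\it The sequence $Z_k$ is log-concave.} The operator $\Gamma(0)$ is the projection onto $\Omega$, and $H$ conserves the particle number. Therefore
$$\tr\Big(\Gamma(0)\prod_x(1-zb_x)\ e^{-\beta H}\prod_x(1+zb_x^*)\Big)=\sum_{k=0}^n(-z^2)^kZ_k(\beta).$$
By \eqref{special} and Proposition \ref{prop_LY}, this is a stable polynomial in $z$ with real coefficients. It equals $1$ at $z=0$, so all its roots are real. It follows that $\sum_kZ_k\zeta^k$ has only real roots, and Newton's inequalities give
\begin{equation}\label{Newton}
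Z_k(\beta)^2\geq Z_{k-1}(\beta)\,Z_{k+1}(\beta),\qquad1\leq k\leq n-1.
\end{equation}

\noindent{\bf Step 2:} {\it The amplitudes of a free evolution.} Let $A$ be an operator on $\gH$ which commutes with $T$. Then $|A|$ commutes with $T$, and it is diagonal in some Kramers basis $(u_j,Tu_j)_{j=1}^n$. We denote its eigenvalues by $s_1\geq\dots\geq s_n$, each being counted once for the two vectors $u_j$ and $Tu_j$. We can write $A=O|A|$ with $O$ unitary and commuting with $T$. To define $O$ on $\ker A$, send a Kramers basis of $\ker A$ to one of $\ker A^*$.

Next, we have
$$\sum_xb_x^*=\frac12\sum_ea^*(e)\,a^*(Te),$$
where $e$ runs over the canonical basis. The summand is sesquilinear in $e$, so the sum is the same in every orthonormal basis. Consequently $\Gamma(O)\Omega_k=\Omega_k$, and $\Omega_k$ may be computed with the $b(u_j)$ in place of the $b_x$. We obtain
\begin{equation}\label{elementary}
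\pscal{\Omega_k,\Gamma(A)\Omega_k}=\sum_{|X|=k}\ \prod_{j\in X}s_j^2\ \geq\ s_1^2\cdots s_k^2=\|\wedge^{2k}A\|,
\end{equation}
where $X$ now runs over subsets of $\{1,\dots,n\}$. We also have
\begin{equation}\label{Kramers}
\|\wedge^{2k+1}A\|=s_1^2\cdots s_k^2\,s_{k+1}=\|\wedge^{2k}A\|^{1/2}\,\|\wedge^{2k+2}A\|^{1/2}.
\end{equation}

\noindent{\bf Step 3:} {\it The amplitudes determine the ground state energy.} For $f,g\in\gH$, the operator $R=|f\rangle\langle g|+|Tf\rangle\langle Tg|$ commutes with $T$. Expanding the normal symbol $\exp(\sigma\bar\psi R\psi)$, we find
$$\Gamma(1+\sigma R)=1+\sigma\,d\Gamma(R)+\sigma^2\,b(f)^*b(g).$$
Thus $1+G\,b(f)^*b(g)$ is the average of $\Gamma(1+\sigma R)$ over $\sigma=\pm\sqrt G$. We use this for each interaction factor of $S_m^m$, with independent signs. Since $\Gamma$ is multiplicative, we get
$$S_m^m=\mathbb E\,\Gamma(A_m),$$
where $A_m$ is a random operator which commutes with $T$.

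By the triangle inequality and \eqref{elementary}, the norm of $S_m^m$ on $\wedge^{2k}\gH$ is at most
$$\mathbb E\,\|\wedge^{2k}A_m\|\leq\mathbb E\,\pscal{\Omega_k,\Gamma(A_m)\Omega_k}=\pscal{\Omega_k,S_m^m\,\Omega_k}.$$
Letting $m\to\infty$ gives the first inequality in
\begin{equation}\label{sandwich}
e^{-\beta E(2k)}\leq Z_k(\beta)\leq\binom nk e^{-\beta E(2k)}.
\end{equation}
The second follows from the definition of $Z_k$. In the same way, \eqref{Kramers} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{sandwich_odd}
e^{-\beta E(2k+1)}\leq Z_k(\beta)^{1/2}\,Z_{k+1}(\beta)^{1/2}.
\end{equation}

\noindent{\bf Step 4:} {\it Conclusion.} By \eqref{sandwich}, $-\beta^{-1}\log Z_k(\beta)\to E(2k)$ as $\beta\to\infty$. In this limit, \eqref{Newton} becomes \eqref{even} and \eqref{sandwich_odd} becomes \eqref{odd}.

Given $k$, inequality \eqref{even} allows us to choose $\mu$ with
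$$E(2k)-E(2k-2)\leq2\mu\leq E(2k+2)-E(2k),$$
one of the two conditions being dropped if $k=0$ or $k=n$. Then $N=2k$ minimizes $E(N)-\mu N$ among even $N$ by \eqref{even}, hence among all $N$ by \eqref{odd}.\qed

\section{Proof of Theorem \ref{thm_dom}}\label{sec_dom}

\noindent{\bf Step 1:} {\it A stable polynomial in two variables.} Let $\kappa_x\in\{+,-\}$ be the sign of $\lambda_x$, chosen arbitrarily if $\lambda_x=0$. With $S_m$ and $\tau$ as in \eqref{Trotter}, define
$$P_m(u,v)=\tr\bigg(S_m\prod_x\big(1+\tau|\lambda_x|\,u\,K_x^{\kappa_x}\big)\big(1+\tau|\lambda_x|\,v\,K_x^{-\kappa_x}\big)\bigg)^m,$$
the trace being taken after the $m$th power. By Proposition \ref{prop_LY}, $P_m$ is stable and has real coefficients. By \eqref{special}, for fixed $u,v\in\C$,
\begin{equation}\label{limitP}
\lim_{m\to\infty}P_m(u,v)=\tr\exp\Big(-\beta H+\beta(u-v)V+\beta(u+v)\sum_x|\lambda_x|(b_x^*-b_x)\Big).
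\end{equation}
In particular, $P_m(0,0)>0$ for large $m$, so that $P_m$ is not identically zero.

\medskip

\noindent{\bf Step 2:} {\it Proof of \eqref{dom}.} For $m$ large, let $D$ be the degree of $P_m$ in $v$, and consider
$$g(z)=z^D\,P_m\Big(\frac z2,-\frac1{2z}\Big).$$
This is a polynomial with real coefficients. If $\Im z>0$, both arguments of $P_m$ lie in the upper half-plane, so $g(z)\neq0$. Hence $g(z)=c\prod_j(z-r_j)$ with real $r_j$, and
$$|g(1)\,g(-1)|=c^2\prod_j|1-r_j^2|\leq c^2\prod_j(1+r_j^2)=|g(i)|^2.$$
In other words,
$$\Big|P_m\Big(\frac12,-\frac12\Big)\,P_m\Big(-\frac12,\frac12\Big)\Big|\leq\Big|P_m\Big(\frac i2,\frac i2\Big)\Big|^2.$$
By \eqref{limitP}, the left side converges to the left side of \eqref{dom}. On the right side, the perturbation is
$$i\sum_x|\lambda_x|(b_x^*-b_x)=e^{i\pi\cN/4}\,\Delta\,e^{-i\pi\cN/4}.$$
Since $H$ commutes with $\cN$, this proves \eqref{dom}.

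\medskip

\noindent{\bf Step 3:} {\it Proof of \eqref{corr}.} By Proposition \ref{prop_LY}, the polynomial
$$\big\langle(1+uK_x^\pm)(1+vK_y^+)\big\rangle=1+c_1u+c_2v+c_3uv$$
is stable and has real coefficients. We claim that $c_3\leq c_1c_2$. This is clear if $c_2=c_3=0$. Otherwise, for $\Im u>0$, its root $v=-(1+c_1u)/(c_2+c_3u)$ satisfies
$$0\geq\Im v=\frac{(c_3-c_1c_2)\,\Im u}{|c_2+c_3u|^2},$$
which proves the claim.

Only the terms which conserve $\cN$ contribute to the expectations. Thus $c_1=\pm\pscal{n_x}$, $c_2=\pscal{n_y}$ and
$$c_3=\pm\pscal{n_xn_y}-\pscal{b_x^*b_y}-\pscal{b_xb_y^*}=\pm\pscal{n_xn_y}-2\pscal{b_x^*b_y},$$
where we have used that $x\neq y$. The inequality $c_3\leq c_1c_2$, for the two choices of sign, is \eqref{corr}.\qed

\section{Proof of Theorem \ref{thm_thermo}}\label{sec_thermo}

\noindent{\bf Step 1:} {\it Comparison of the two pressures.} We apply \eqref{dom} to $H_\Lambda$ with $\lambda_x=sw_x$ and $s>0$, and take logarithms. In the case $\beta=\infty$, we first let $\beta\to\infty$ at fixed $\Lambda$. Since $p(0)=q(0)$, the limit of large $\Lambda$ gives
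\begin{equation}\label{second_diff}
p(s)+p(-s)-2p(0)\leq2\big(q(s)-q(0)\big).
\end{equation}
Dividing by $s$ and letting $s\to0^+$, we obtain \eqref{jump}.

\medskip

\noindent{\bf Step 2:} {\it The pairing amplitude for $d\leq2$ and $\beta<\infty$.} This step is the argument of Mermin and Wagner \cite{MW}, written in position space. Let $0<s\leq1/2$, and let $\pscal{\cdot}_s$ be the Gibbs state of
$$H_s=H_\Lambda-s\sum_{x\in\Lambda}|w_x|(b_x+b_x^*).$$
Bogoliubov's inequality states that, for any operator $A$ and any self-adjoint $B$,
$$\big|\pscal{[B,A]}_s\big|^2\leq\frac\beta2\,\pscal{AA^*+A^*A}_s\,\pscal{[B,[H_s,B]]}_s .$$
We fix $y\in\Lambda$ and choose $A=b_y^*-b_y$ and $B=\sum_x\varphi(x)n_x$, where
$$\varphi(x)=\Big(1-\frac{\log(1+|x-y|)}{\log R}\Big)_+,\qquad R=s^{-1/4}.$$
Then $\|A\|\leq1$ and $[B,A]=2(b_y+b_y^*)$.

The interaction and the on-site part of $h$ commute with $B$. If $r$ is the range of $h$, it follows that
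$$\big\|[B,[H_s,B]]\big\|\leq C\sum_{|x-x'|\leq r}\big(\varphi(x)-\varphi(x')\big)^2+4s\sum_x\varphi(x)^2\leq\frac{C}{\log R}+CsR^2 .$$
The last bound uses $d\leq2$. Here and below, $C$ depends only on the off-site part of $h$. With our choice of $R$, we conclude that
$$\big|\pscal{b_y+b_y^*}_s\big|\leq C\Big(\frac\beta{|\log s|}\Big)^{1/2},$$
uniformly in $y$ and $\Lambda$. The right side increases with $s$. Integrating the derivative of the finite-volume pressure and passing to the limit, we get
\begin{equation}\label{MWbound}
q(s)-q(0)\leq Cs\Big(\frac\beta{|\log s|}\Big)^{1/2},\qquad0<s\leq\frac12.
\end{equation}

\noindent{\bf Step 3:} {\it Conclusion.} Let $0<\delta\leq1/4$. We use the convexity of $p$, including the bound $p(\delta)+p(-\delta)\geq2p(0)$, and then \eqref{second_diff} and \eqref{MWbound}. This gives
$$p'(\delta^+)-p'\big((-\delta)^-\big)\leq\frac{p(2\delta)+p(-2\delta)-2p(0)}{\delta}\leq C\Big(\frac{\beta}{|\log2\delta|}\Big)^{1/2}.$$
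For any $s_0\in\R$, the operator $H_\Lambda-s_0\sum_xw_xn_x$ is again the restriction of a periodic attractive Hubbard model, with the same off-site hopping. The last estimate therefore holds around every $s_0$, with the same constant. Letting $\delta\to0$ shows that $p$ is differentiable. Choosing $s_0=(s+s')/2$ and $\delta=|s-s'|/2$ gives \eqref{modulus}.\qed

\appendix
\section{Proof of Lemma \ref{lem_LS}}\label{app}

We may assume that $P$ is not identically zero. We fix all the variables other than $u$ and $v$ in the upper half-plane. Then $c=\partial_u\partial_vP$ is a constant, and we have to show that $P(u,v)\neq Gc$ when $\Im u>0$ and $\Im v>0$. This is clear if $c=0$.

If $c\neq0$, write $\partial_uP=c\,(v-v_0)$. This function is the limit of $P(i\rho,v)/(i\rho)$ as $\rho\to+\infty$, so $\Im v_0\leq0$ by Hurwitz's theorem. For $\Im v>0$ we can then write
$$P(u,v)=c\,(v-v_0)\big(u-u_0(v)\big),$$
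where $\Im u_0(v)\leq0$ by stability. Thus $P/c$ is the product of two numbers of the open upper half-plane. Such a product does not belong to $[0,\infty)$, so it differs from $G$.\qed

\end{document}
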